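\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Cau}{\mathfrak C}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Cauchy limit laws for square roots modulo one]{Kesten's theorem on curves and Cauchy limit laws for $\sqrt n$ modulo one at all intermediate scales}
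\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the fluctuations of the sequence $\sqrt n \bmod 1$, $n\le N$, on every scale between the mean spacing and the length of the circle. If $L\to\infty$ and $L/N\to0$, the number of points in a random interval of length $L/N$, once centred and divided by $\log(L+\sqrt{LN}\,\|2L/\sqrt N\|)$, converges to a Cauchy law. The case of fixed $L$ is the theorem of Elkies and McMullen~\cite{EM}. We deduce the result from a version of Kesten's theorem in which the starting point of a random rotation is a H\"older function of its angle, with any exponent above the sharp threshold $1/2$. The proof combines a reciprocity formula with a multi-equidistribution statement for affine lattices, derived from a theorem of Kim~\cite{Kim}.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper connects two subjects, the statistics of sequences modulo one and limit theorems for circle rotations. For the first, we find the limit law of the counting function of $\sqrt n\bmod 1$ at all intermediate scales (Theorem~\ref{thm:sqrt}). For the second, we prove Kesten's theorem along curves, together with a limit law for the increments of the ergodic sums in the angle (Theorem~\ref{thm:kesten}).

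Throughout, $\|x\|$ is the distance from $x$ to the nearest integer, $\Rightarrow$ denotes convergence in law, and $\Cau$ is a standard Cauchy variable, with density $1/(\pi(1+x^2))$.

\subsection{Square roots modulo one}
A basic test of the randomness of a sequence modulo one is to count its points in a randomly placed short interval. For $0<L<N$ and $x\in[0,1]$, put
\[
\mathcal N_{N,L}(x):=\#\bigl\{1\le n\le N:\ \sqrt n\in(x,x+L/N]+\Z\bigr\}.
\]
For $N$ independent uniform points, such a count is asymptotically Poisson when $L$ is fixed. It is asymptotically Gaussian, with fluctuations of size $\sqrt L$, at the \emph{intermediate scales} $L\to\infty$, $L/N\to0$.

For fixed $L$, Elkies and McMullen~\cite{EM} proved that $\mathcal N_{N,L}$ has a limit law. It is described by a random affine lattice and is not Poisson. Browning and Vinogradov~\cite{BV} made their theorem on gaps effective, and Radziwi{\l}{\l} and Technau~\cite{RT} reproved it by the circle method. El-Baz, Marklof and Vinogradov~\cite{EMV} showed that the pair correlation is nevertheless Poisson, so that the variance of the count tends to $L$ once the perfect squares are removed.

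Much less is known at intermediate scales, for this or any other arithmetic sequence; see the discussion in Yesha~\cite{Yesha}, where Gaussian fluctuations are obtained for typical dilates of lacunary sequences. Lutsko~\cite{Lutsko} obtained leading terms for long-range correlations, but these do not describe the fluctuations. To our knowledge, no limit law for $\mathcal N_{N,L}$ was known for any $L\to\infty$. We treat the entire range.

Let $V_{N,L}(x)$ be the Lebesgue measure of the set of \emph{real} $u\in(0,N]$ with $\sqrt u\in(x,x+L/N]+\Z$. Summing the lengths of its components gives $V_{N,L}(x)=L+O(L/\sqrt N)$.

\begin{theorem}\label{thm:sqrt}
Let $L=L(N)$ satisfy $L\to\infty$ and $L/N\to0$. Let $x$ have an absolutely continuous law on $[0,1]$. Then
\[
4\pi\,\frac{\mathcal N_{N,L}(x)-V_{N,L}(x)}{\log\bigl(L+\sqrt{LN}\,\|2L/\sqrt N\|\bigr)}\ \Rightarrow\ \Cau
\qquad\text{as }N\to\infty .
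\]
\end{theorem}

\begin{remark}
The typical fluctuation is thus of order $\log L$, although the pair correlation is that of independent points. For $L\le\sqrt N/4$ the theorem reads
\[
\frac{\mathcal N_{N,L}(x)-L}{\log L}\ \Rightarrow\ \frac{3}{8\pi}\,\Cau .
\]
From $L\asymp\sqrt N$ on, the answer depends on the arithmetic of $L$. The denominator in Theorem~\ref{thm:sqrt} is asymptotic to $\frac12\log(LN)$ if $\|2L/\sqrt N\|\ge N^{-o(1)}$, and it drops to $\log L$ when $2L/\sqrt N$ is an integer.
\end{remark}

\begin{remark}
Our proof uses $L/N\to0$ to show that the two endpoints of the interval have essentially independent rational approximations. This fails when, for instance, $L/N=1/2$.

\medskip
\textbf{Question}: What is the limit law when $L/N$ tends to a rational number in $(0,1)$?
\end{remark}

\subsection{Random rotations}
Let $\psi(x):=\{x\}-\frac12$. Kesten~\cite{K} proved that $(\log M)^{-1}\sum_{m\le M}\psi(m\alpha+\xi)$ converges to a Cauchy law when $(\alpha,\xi)$ is uniform on the unit square. Dolgopyat and Fayad~\cite{DF} obtained a higher-dimensional analogue, and Dolgopyat and Sarig~\cite{DS} a version with random $\alpha$ and random $M$. Square roots lead to the same sums with $(\alpha,\xi)=(2x,x^2)$, where only one random parameter is available. Accordingly, for $\phi:\R\to\R$ we put
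\[
S_M(\alpha):=\sum_{m=1}^M\psi\bigl(m\alpha+\phi(\alpha)\bigr).
\]
We call $\phi$ \emph{irrational} if $\{\alpha:\phi(\alpha)\in\Q+\Q\alpha\}$ has Lebesgue measure zero.

\begin{theorem}\label{thm:kesten}
Let $\phi$ be irrational and locally H\"older with exponent $\vartheta\in(\frac12,1]$. Let $\alpha$ have an absolutely continuous law on $\R$.
\begin{enumerate}
\item[(a)] As $M\to\infty$, we have $4\pi S_M(\alpha)/\log M\Rightarrow\Cau$.
\item[(b)] Along any sequence of pairs $(M,h)$ with $h\to0^+$ and $M^2h\to\infty$,
\[
4\pi\,\frac{S_M(\alpha+h)-S_M(\alpha)}{\log\bigl(M^2h+M^2\sqrt h\,\|Mh\|\bigr)}\ \Rightarrow\ \Cau .
\]
\end{enumerate}
\end{theorem}

No Diophantine condition is imposed on $\phi$ or $h$. Irrational constants are allowed as $\phi$. They correspond to the question about a fixed starting point raised in~\cite{DFs,Bo1}, for which we make no claim of priority; our concern is the dependence of $\phi$ on $\alpha$, and part (b). The regularity assumption is sharp.

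\begin{proposition}\label{prop:sharp}
There is an irrational $\phi$, H\"older with exponent $\frac12$, for which $4\pi S_M(\alpha)/\log M\Rightarrow2\Cau$ along a subsequence.
\end{proposition}

\subsection*{Strategy of the proof}
A reciprocity law of Hardy--Littlewood type~\cite{HL} expresses $S_M(\alpha)$ as a sum over the convergents $p/q$ of $\alpha$ with $q\le M$. The formula is a close relative of Knuth's formula for generalized Dedekind sums~\cite{Knuth}. Its large terms are approximately
\begin{equation}\label{eq:term}
\frac{B(q\phi(\alpha)+qM\alpha)-B(q\phi(\alpha))}{q(q\alpha-p)},
\end{equation}
where $B$ is a periodic primitive of $\psi$. As in~\cite{DF,DS}, the Cauchy law appears once the small denominators, marked by their phases, are shown to form a Poisson process.

For $q\asymp2^t$, the denominator in \eqref{eq:term} and the phase $q\phi(\alpha)$ are functions of one affine lattice, which is decided by the binary digits of $\alpha$ near the place $2t$. The phase $qM\alpha$ is decided near the place $t+\log_2M$. For most tuples of values of $t$ all these places are far apart, and we integrate them out one at a time.

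This requires equidistribution of the affine lattice on most short intervals. For that we use the scheme of Aggarwal, Das and Ghosh~\cite{ADG}: apply Kim's theorem on each interval, after showing that most base points avoid both the cusp and the closed $\SL_2(\R)$-orbits. Their avoidance estimate concerns a fixed non-Liouville shift. Our shift moves with $\alpha$ and may be Liouville, and we prove the estimate we need directly in Section~\ref{sec:thin}.

In part (b), the convergents of $\alpha$ and $\alpha+h$ with $q>h^{-1/2}$ give two independent Poisson processes. Those with $q<h^{-1/2}$ are common to both numbers, but their phases differ by about $qMh$, so their contributions cancel only for $q<1/\|Mh\|$. Adding the logarithmic lengths of the three surviving ranges gives the normalization. Finally, $Mh$ may be very close to a rational with denominator $d\ge2$, and then the phases $qMh$ do not equidistribute. The scale of the limit law turns out not to depend on $d$. Borda~\cite{Bo2} found a similar independence for the constant in Kesten's theorem for intervals.

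\section{Notation I}

\subsection{Conventions}
Every absolutely continuous law is a limit, in total variation, of finite mixtures of uniform laws on dyadic intervals. We therefore assume that $\alpha$ is uniform on a fixed dyadic interval $I$ of length at most $1$. We write $\E_s$ for conditional expectation with respect to the dyadic intervals $J\subset I$ of length $2^{-s}$, and $\alpha_J$ for the midpoint of $J$. Also $\T=\R/\Z$ and $e(x)=e^{2\pi ix}$.

All limits are taken along the sequence in Theorem~\ref{thm:kesten}, or along a subsequence. The letter $T$ denotes the logarithm in the denominator of (a) or (b), so $T\to\infty$. Put
\[
g:=\lfloor T^{1/4}\rfloor,\qquad \tau:=\lfloor\log_2M\rfloor .
\]
A quantity is \emph{negligible} if it is $O(T^{-A})$ for every $A$; an example is $T2^{-g}$. The symbols $O_\Pb$ and $o_\Pb$ denote bounds in probability. Until \S\ref{sec:end}, the function $\phi$ is only assumed to be locally $\vartheta$-H\"older with $\vartheta>\frac12$.

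The letter $\beta$ stands for $\alpha$ or $\alpha+h$. A union bound gives
\begin{equation}\label{eq:union}
\Pb\bigl(\|n\beta\|\le\eta\text{ for some }1\le n\le Q\bigr)\ll Q\eta .
\end{equation}

\subsection{Continued fractions}
Let $a_k$ and $p_k/q_k$, $k\ge0$, be the partial quotients and convergents of an irrational $\beta$, with $(p_{-1},q_{-1})=(1,0)$. Put $\e_k:=q_k\beta-p_k$ and $z_k:=q_k\e_k$. For $k\ge0$,
\begin{equation}\label{eq:cf}
\sgn\e_k=(-1)^k,\qquad|\e_k|<1/q_{k+1},\qquad a_{k+1}<1/|z_k|<a_{k+1}+2 .
\end{equation}
By Legendre's theorem, a reduced fraction with $q|q\beta-p|<\frac12$ is a convergent.

A reduced fraction $p/q$ has \emph{level} $t$ if $2^t<q\le2^{t+1}$. The set $\cF_t$ of these fractions is $4^{-t-1}$-separated. We write $k\sim t$ if $p_k/q_k\in\cF_t$, and $k\sim\cT$ if $k\sim t$ for some $t\in\cT$. Since $q_{k+2}\ge2q_k$, each level contains at most two convergents.

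\subsection{Affine lattices}
Let $\Y$ be the space of translates $\Lambda+v$ of unimodular lattices $\Lambda\subset\R^2$. We use the supremum norm on $\R^2$. Let $\mu_\infty$ be the Haar probability measure on $\Y$. For $d\ge1$, let $\Y_d$ be the set on which $v$ has exact order $d$ in $\R^2/\Lambda$. This is a closed $\SL_2(\R)$-orbit, and $\mu_d$ denotes its invariant probability measure. Put
\[
D_t:=\begin{pmatrix}2^t&0\\0&2^{-t}\end{pmatrix},\qquad
u(x):=\begin{pmatrix}1&x\\0&1\end{pmatrix}.
\]
The \emph{phase} of $w\in\Lambda$ is $v\wedge w=v_1w_2-v_2w_1\in\T$; it does not depend on the choice of $v$. Under $\mu_d$ and given $\Lambda$, the phase of a primitive vector has a law $\nu_d$. Here $\nu_\infty$ is Lebesgue measure, and for finite $d$ the measure $\nu_d$ is the law of the first coordinate of a random point of exact order $d$ in $\T^2$.

\subsection{Blocks}
\begin{definition}
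A \emph{block} is a sequence of triples $(\cT,\beta,\xi)$. Here $\cT\subset[g^2,\tau-g^2]$ is a set of $O(T)$ consecutive integers, $\beta$ is $\alpha$ or $\alpha+h$, and $\xi$ is a function of $\alpha\in I$ with bounded $\vartheta$-H\"older seminorm. The block has \emph{type $\infty$} if, for all fixed $j\ge1$ and $n\in\Z$,
\begin{equation}\label{eq:type}
\max_{t\in\cT}\ \Pb\bigl(\|n\beta+j\xi\|\le2^{g-t}\bigr)\to0 .
\end{equation}
It has \emph{type $d$}, with $d<\infty$, if there is a reduced fraction $a/d$ such that $\|\xi-a/d\|\le2^{-t-g}$ on $I$ for all $t\in\cT$.
\end{definition}

To a block we attach
\[
\omega:=\phi(\beta)+M\beta,\qquad y_t(\alpha):=D_t\bigl(u(\beta)\Z^2+(\xi,0)\bigr)\in\Y .
\]
The lattice underlying $y_t$ consists of the vectors $(2^t(q\beta-p),2^{-t}q)$, and the phase of such a vector is $q\xi$. Estimates for a block are always uniform in $t\in\cT$.

\section{Points in a thin box}\label{sec:thin}
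The following proposition keeps our base points away from the orbits $\Y_d$. Its proof uses the dichotomy behind Sprind\v{z}uk's method and the inhomogeneous transference principle of Beresnevich and Velani~\cite{BeV}.

\begin{proposition}\label{prop:thin}
Consider a block of type $\infty$, and fix $j\ge1$. Put $s=t-g$ and $\eta=2^{-g/4}$. Then
\[
\Pb\bigl(\|n\beta+j\xi\|\le\eta2^{-s}\text{ for some }|n|\le\eta2^s\bigr)\to0 .
\]
\end{proposition}

\begin{proof}
We claim that for $Q\ge1$ and $0<\delta\le1$,
\begin{equation}\label{eq:dyadic}
\Pb\bigl(\|n\beta+j\xi\|\le\delta/Q\text{ for some }Q<|n|\le2Q\bigr)\ll_j\delta^{1/2}+Q^{1/2-\vartheta}.
\end{equation}
Enlarging $\delta$, we may assume $\delta\ge Q^{1-2\vartheta}$. We may also assume that $\delta$ is small. Cut $I$ into intervals of length $\asymp\delta^{1/2}Q^{-2}$. On each of them $j\xi$ varies by $O(Q^{-2\vartheta})=O(\delta/Q)$. Hence, for a given pair $(n,p)$, the solutions of
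\[
|n\beta-p+j\xi|\le\delta/Q
\]
occupy a proportion $O(\delta^{1/2})$ of the interval. The intervals on which only one pair has solutions thus contribute $O(\delta^{1/2})$.

If two pairs $(n,p)\ne(n',p')$ have solutions in the same interval, then
\[
|(n-n')\beta-(p-p')|\ll\delta^{1/2}/Q
\]
on the whole interval. In particular $n\ne n'$. By \eqref{eq:union}, such intervals have total measure $O(\delta^{1/2})$. This proves \eqref{eq:dyadic}.

Fix $Q_0\ge1$, and sum \eqref{eq:dyadic} over $Q=2^iQ_0\le\eta2^s$, $i\ge0$, with $\delta=\eta Q2^{-s}$. The integers $|n|>Q_0$ contribute $O(\eta+Q_0^{1/2-\vartheta})$. The others contribute $o(1)$, by \eqref{eq:type}. Now let $Q_0\to\infty$.
\end{proof}

\section{Equidistribution on short intervals}
In this section we prove the following.

\begin{proposition}\label{prop:local}
Consider a block of type $d\le\infty$. Let $F$ be a bounded Borel function on $\Y$ which is continuous at $\mu_d$-almost every point. Then
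\[
\E\bigl|\E_{2t-2g}F(y_t)-\mu_d(F)\bigr|\to0,\qquad
\E\bigl|F(y_t)-\E_{2t+2g}F(y_t)\bigr|\to0 .
\]
\end{proposition}

\subsection{Kim's theorem}
For $b\in\T^2$, let $\|b\|$ be the distance to $0$, and put
\[
\zeta(b,R):=\min\Bigl\{n\ge1:\ \min_{1\le j\le n}\|jb\|\le n^2/R\Bigr\}.
\]
For $A\in\SL_2(\R)$, let $\|A\|$ be the largest modulus of an entry. The next statement is the two-dimensional case of Kim's theorem. In this dimension, effective equidistribution was first proved by Str\"ombergsson~\cite{Str}.

\begin{theorem}[{\cite[Thm.~1.3]{Kim}}]\label{thm:kim}
There are $\delta_1>0$ and a Sobolev norm $\mathcal S$ with the following property. If $f\in C_c^\infty(\Y)$, $r\ge0$, and $y=A(\Z^2+b)$ with $\|A\|\le\zeta(b,2^{r/2})^{\delta_1}$, then
\[
\int_{-1/2}^{1/2}f(D_ru(x)y)\,dx=\mu_\infty(f)+O\bigl(\mathcal S(f)\,\zeta(b,2^{r/2})^{-\delta_1}\bigr).
\]
\end{theorem}

\begin{corollary}\label{cor:kim}
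Let $r\to\infty$, and let $y=A(\Z^2+b)$ vary with $A$ bounded. Suppose that either $d<\infty$ and $y\in\Y_d$, or $d=\infty$ and $2^{r/2}\|jb\|\to\infty$ for every $j\ge1$. If $x$ is uniform on $[-\frac12,\frac12]$, then the law of $D_ru(x)y$ converges to $\mu_d$.
\end{corollary}

\begin{proof}
For $d=\infty$ the hypothesis gives $\zeta(b,2^{r/2})\to\infty$, so Theorem~\ref{thm:kim} applies. For $d<\infty$ the assertion is that expanding horocycle arcs equidistribute in the finite volume quotient $\Y_d$ of $\SL_2(\R)$, uniformly for base points in a compact set. This is the classical consequence of mixing; see \cite[Prop.~2.2.1]{KM}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:local}}
Choose any sequence $t\in\cT$, and put $s=t-g$. Let $J$ be a dyadic interval of length $4^{-s}$, and write $\alpha=\alpha_J+4^{-s}x\in J$. Since $t\ge g^2$, we have $2^{s(1-2\vartheta)}\le4^{-g}$ for large $T$. Therefore
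\begin{equation}\label{eq:rescale}
\begin{aligned}
y_s(\alpha)&=u(x)y_s(\alpha_J)+(O(4^{-g}),0),\\
y_t(\alpha)&=D_gu(x)y_s(\alpha_J)+(O(2^{-g}),0).
\end{aligned}
\end{equation}

Suppose first that $d=\infty$. By Proposition~\ref{prop:thin}, we can let $j_0\le g$ tend to infinity so slowly that the union over $j\le j_0$ of the events in that proposition has probability $o(1)$. Fix $R>1$, and write $y_s(\alpha_J)=\Lambda+v$. Call $J$ \emph{good} if
\begin{enumerate}
\item[1.] $\Lambda$ has no nonzero vector of norm at most $1/R$, and
\item[2.] for $1\le j\le j_0$, the set $\Lambda+jv$ has no point of norm at most $2^{-g/3}$.
\end{enumerate}
If the first condition fails, then for every $\alpha\in J$ the lattice underlying $y_s(\alpha)$ has a nonzero vector of norm at most $2/R$. By \eqref{eq:union} this has probability $O(R^{-2})$. If the second fails, then by \eqref{eq:rescale} all of $J$ lies in the union above. So the intervals which are not good have total probability $O(R^{-2})+o(1)$.

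Along any sequence of good intervals, $y_s(\alpha_J)=A(\Z^2+b)$ with $A$ bounded and $\|jb\|\gg_R2^{-g/3}$ for $j\le j_0$. By Corollary~\ref{cor:kim} with $r=g$ and by \eqref{eq:rescale}, the law of $y_t$ conditioned on $J$ converges to $\mu_\infty$. Hence the average of $F(y_t)$ over $J$ tends to $\mu_\infty(F)$, uniformly over good $J$. Letting $R\to\infty$ proves the first assertion.

If $d<\infty$, replace $\xi$ by $a/d$. This translates $y_t$ by $O(2^{-g})$ and puts $y_s(\alpha_J)$ in $\Y_d$. The same argument then applies, with the second condition omitted.

For the second assertion, choose $\alpha'$ uniformly in the dyadic interval of length $2^{-2t-2g}$ containing $\alpha$. Then $y_t(\alpha')$ is the image of $y_t(\alpha)$ under an affine map which tends uniformly to the identity. By the first assertion, the pair $(y_t(\alpha),y_t(\alpha'))$ converges in law to $(y,y)$, where $y$ has law $\mu_d$. Thus $\E|F(y_t(\alpha))-F(y_t(\alpha'))|\to0$, which suffices.\qed

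\section{Multi-equidistribution of resonances}
A finite family of blocks $(\cT_i,\beta_i,\xi_i)$ of types $d_i$ is \emph{compatible} if
\begin{enumerate}
\item[1.] blocks with the same $\beta$ have disjoint sets of levels,
\item[2.] $4^th\to\infty$ uniformly on the levels of every block with $\beta=\alpha+h$, and
\item[3.] the limits $\lambda_i:=\lim|\cT_i|\log2/T$ exist.
\end{enumerate}
Let $\Xi$ be the point process consisting of the points
\[
\bigl(i,\ Tq(q\beta_i-p),\ q\xi_i,\ q\omega_i\bigr)\in\{i\}\times\R\times\T^2,
\qquad p/q\in\cF_t,\quad t\in\cT_i .
\]
This section is devoted to the following proposition.

\begin{proposition}\label{prop:poisson}
For a compatible family, $\Xi$ converges in law to the Poisson process whose intensity $\mathfrak m$ equals $\frac6{\pi^2}\lambda_i\,dz\,d\nu_{d_i}(\theta)\,d\theta'$ on the $i$-th component.
\end{proposition}

\subsection{Slow and fast sums}
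Given a block, a \emph{sum of level $t$} is a function of $\alpha$ of the form
\[
X=\sum_\iota b_\iota\,H(n_\iota\xi,n_\iota\omega).
\]
Each index $\iota$ is attached to a fraction $p/q\in\cF_t$, with at most two indices per fraction. The weight $b_\iota$ is a function of $\alpha\in\R$, supported in $|\beta-p/q|\le q^{-2}$, with total variation $O(T)$. The $n_\iota$ are integers with $2^{t-g}\le|n_\iota|\ll2^t$, and $H$ is a fixed Lipschitz function on $\T^2$.

The sum is \emph{slow}, with \emph{scale} $s=2t$, if $H$ depends only on its first variable. It is \emph{fast}, with scale $s=t+\tau$, if $\int H(\theta,\theta')\,d\theta'=0$ for every $\theta$.

\begin{lemma}\label{lem:scales}
If $X$ is slow or fast, then $\E|X-\E_{s+2g}X|$ is negligible. If $X$ is fast, then $\E|\E_{s-2g}X|$ is negligible. If $X$ is slow, then on each dyadic interval $J$ of length $2^{2g-s}$ we have, with a uniformly negligible error,
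\begin{equation}\label{eq:slow}
\E_{s-2g}X=\frac1{|J|}\sum_{\iota:\ p/q\in\beta(J)}H\bigl(n_\iota\xi(\alpha_J)\bigr)\int_\R b_\iota .
\end{equation}
\end{lemma}

\begin{proof}
The supports of the $b_\iota$ have bounded overlap, and $O(4^t)$ of them meet $I$. Hence $\sum|b_\iota|\ll T$, and
\[
\sum_\iota\E|b_\iota-\E_rb_\iota|\ll4^tT2^{-r},
\]
which is negligible for $r\ge2t+2g$. Moreover, on an interval of length at most $2^{2g-2t}$, the functions $n_\iota\xi$ and $n_\iota\phi(\beta)$ vary by $O(2^{t-2\vartheta(t-g)})=O(2^{-g})$.

For a slow sum these two facts give the first assertion. The second fact also gives \eqref{eq:slow}, since the $O(1)$ supports which straddle an endpoint of $J$ contribute $O(T4^{-g})$.

For a fast sum we have $s-2g\ge2t+2g$, because $t\le\tau-g^2$. So on dyadic intervals of length $2^{-s\pm2g}$ we may treat $b_\iota$, $n_\iota\xi$ and $n_\iota\phi(\beta)$ as constants, at a negligible cost in $L^1$. What remains is the linear function $n_\iota M\beta$. On the shorter intervals it varies by $O(4^{-g})$. On the longer ones it runs through at least $2^g$ periods, so the average of $H$ is $O(2^{-g})$.
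\end{proof}

\subsection{Resonances at close levels}
Fix a compatible family and $C>0$. A \emph{resonance} is a point $(i,z,\theta,\theta')$ of $\Xi$ with $|z|\le C$. By Legendre's theorem and Lemma~\ref{lem:metric}(ii), the number $Z$ of resonances has bounded exponential moments of every order. For large $T$, a block has at most one resonance at each level.

Two levels $t,t'$ are \emph{close} if one of $2t,\,t+\tau$ is within $4g$ of one of $2t',\,t'+\tau$. Our blocks contain $O(gT)$ close pairs.

\begin{lemma}\label{lem:close}
The event $\mathcal E$ that two distinct resonances have close levels has probability $o(1)$.
\end{lemma}

\begin{proof}
The set of $\alpha$ for which a given block has a resonance at level $t$ is a union of $O(4^t)$ intervals of length $O(4^{-t}/T)$. If $t\le t'$, each of them meets $O(1+4^{t'-t}/T)$ of the intervals belonging to level $t'$ of any block. So the probability of resonances at both levels is
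\[
O\bigl(T^{-2}+T^{-1}4^{t-t'}\bigr).
\]
The close pairs with $|t-t'|\ge R$ therefore contribute $O(g/T+4^{-R})$.

Now fix $R$, and let $|t-t'|<R$. Two distinct resonances with the same $\beta$ would give distinct fractions of levels $t,t'$ at distance $O_R(4^{-t}/T)$. This is impossible for large $T$. A resonance of $\alpha$ and one of $\alpha+h$ give fractions with
\[
|p'/q'-p/q-h|\ll_R4^{-t}/T .
\]
By Lemma~\ref{lem:pairs} there are $o(4^t)$ such pairs with $p/q$ near $I$, uniformly in $t$. Each accounts for a set of measure $O_R(4^{-t}/T)$. Summing over the $O_R(T)$ pairs of levels gives $o(1)$. Finally let $R\to\infty$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:poisson}}
Call $f$ \emph{elementary} if it is supported on one component $i$, where it equals $\varphi(z)e(j\theta+j'\theta')$ with $\varphi\in C_c^1(-C,C)$ and $j,j'\in\Z$. For $t\in\cT_i$, let $X_t(f)$ be the sum of $f$ over the points of level $t$. It is bounded. It is slow if $j'=0$ and fast otherwise. Let $s$ be its scale, and put
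\[
m(f):=\frac{6\log2}{\pi^2}\int f\,dz\,d\nu_{d_i}\,d\theta' .
\]

\emph{One level.} We claim that, with a negligible error in $L^1$,
\begin{equation}\label{eq:one}
\E_{s-2g}X_t(f)=\frac{m(f)+\rho_t}{T},\qquad|\rho_t|\ll1,\qquad\max_t\E|\rho_t|\to0 .
\end{equation}
If $j'\ne0$, then $m(f)=0$, and Lemma~\ref{lem:scales} gives this with $\rho_t=0$. If $j'=0$, define
\[
F_j(\Lambda+v):=2\sum_we(j\,v\wedge w),
\]
where $w$ runs over the primitive vectors of $\Lambda$ with $1<w_2\le2$ and $|w_1w_2|\le\frac14$. A unimodular planar lattice has $O(1)$ primitive vectors in a fixed ball. So $F_j$ is bounded, and it is continuous $\mu_{d_i}$-almost everywhere. Siegel's mean value formula for primitive vectors gives
\[
\mu_{d_i}(F_j)=\frac{6\log2}{\pi^2}\int e(j\theta)\,d\nu_{d_i}(\theta).
\]
Both $X_t(f)$ and $F_j(y_t)$ are slow sums with phases $e(jq\xi_i)$. Their weights at $p/q$ have integrals $(Tq^2)^{-1}\int\varphi$ and $q^{-2}$, respectively. By \eqref{eq:slow}, the function $T\,\E_{s-2g}X_t(f)$ differs negligibly from $(\int\varphi)\,\E_{s-2g}F_j(y_t)$. Now \eqref{eq:one} follows from Proposition~\ref{prop:local}.

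\emph{Several levels.} Let $f_1,\dots,f_r$ be elementary. Let $t_1,\dots,t_r$ be levels of the corresponding blocks, no two of them close. Reorder the functions $X_l=X_{t_l}(f_l)$ so that their scales $s_l$ increase. Consecutive scales then differ by more than $4g$. By Lemma~\ref{lem:scales}, the product $X_1\cdots X_{n-1}$ differs negligibly in $L^1$ from a bounded function which is constant on dyadic intervals of length $2^{2g-s_n}$. So \eqref{eq:one} gives, with a negligible error,
\[
\E[X_1\cdots X_n]=\frac1T\,\E\bigl[(m(f_n)+\rho_{t_n})X_1\cdots X_{n-1}\bigr].
\]
Iterating, again with a negligible error,
\[
\Bigl|\E\prod_{l=1}^rX_l-\prod_{l=1}^r\frac{m(f_l)}T\Bigr|
\ll\sum_{n=1}^rT^{n-r-1}\,\E\bigl|\rho_{t_n}X_1\cdots X_{n-1}\bigr| .
\]
Sum this over all the tuples under consideration. The right side is bounded by $O(1)$ expressions of the form $\E\bigl[Z^{n-1}T^{-1}\sum_t|\rho_t|\bigr]$. These tend to zero by \eqref{eq:one} and the Cauchy--Schwarz inequality.

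There are $o(T^r)$ tuples containing two close levels. Tuples of distinct points at such levels contribute $O(\E[Z^r\mathbf 1_{\mathcal E}])$, which is $o(1)$ by Lemma~\ref{lem:close}. Hence
\begin{equation}\label{eq:factorial}
\E\sum_{\substack{x_1,\dots,x_r\in\Xi\\ \text{distinct}}}f_1(x_1)\cdots f_r(x_r)\ \longrightarrow\ \prod_{l=1}^r\int f_l\,d\mathfrak m .
\end{equation}

\emph{Conclusion.} By linearity and uniform approximation, \eqref{eq:factorial} holds for all continuous $f_l$ supported in $|z|<C$. For such an $f$, expand $\prod_{x\in\Xi}(1+f(x))$. The term of order $r$ has expectation at most $2^{-r}\E(1+2\sup|f|)^Z$ in modulus, so we may pass to the limit term by term. This gives
\[
\E\prod_{x\in\Xi}(1+f(x))\to\exp\int f\,d\mathfrak m .
\]
As $C$ is arbitrary, the Laplace functionals of $\Xi$ converge to those of the Poisson process.\qed

\section{Notation II}
\subsection{The reciprocity formula}
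Let $B(x):=\frac12(\{x\}^2-\{x\}+\frac16)$. This function is Lipschitz, has mean zero, and satisfies $B'=\psi$. For irrational $\beta$ and $k\ge0$, put
\[
W_k(\beta,\xi):=(-1)^k\bigl(a_{k+1}B(q_k\xi)+\psi(q_k\xi)\psi(q_{k-1}\xi)\bigr).
\]
Note that $|W_k|\le a_{k+1}$, and that $W_k$ depends on $\beta$ only through $a_1,\dots,a_{k+1}$. The implied constants in this section are absolute.

\begin{lemma}\label{lem:recip}
For every irrational $\beta$, every $\xi\in\R$ and every $M\ge1$,
\[
\sum_{m=1}^M\psi(\xi+m\beta)=\sum_{k\ge0:\ q_k\le M}\bigl(W_k(\beta,\xi+M\beta)-W_k(\beta,\xi)\bigr)+O(1).
\]
\end{lemma}

\begin{proof}
Both sums are right-continuous in $\xi$, so we may assume $\xi\notin\Q+\Q\beta$. Put $\ell_k(x):=q_k\xi+\e_kx$. Then
\[
\ell_{-1}(x)=-x,\qquad\ell_{k+1}=a_{k+1}\ell_k+\ell_{k-1},\qquad\ell_k(M)\equiv q_k(\xi+M\beta)\pmod 1 .
\]
By the assumption on $\xi$, two consecutive $\ell_k$ are never integers at the same point. For $k\ge0$, the values $\ell_k(0)$ and $\ell_k(M)$ are not integers. Define
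\[
A_k:=\sum_{\substack{0<x\le M\\ \ell_{k-1}(x)\in\Z}}\psi(\ell_k(x)),\qquad
\Delta_k:=\bigl[B(\ell_k)\bigr]_0^M,\qquad
\Pi_k:=\bigl[\psi(\ell_k)\psi(\ell_{k-1})\bigr]_0^M .
\]
The sum to be computed is $A_0$.

The function $\psi(\ell_k)$ has slope $\e_k$, and it jumps by $-(-1)^k$ where $\ell_k\in\Z$. At those points $\psi(\ell_{k-1})=\psi(\ell_{k+1})$. Also $\int_0^M\psi(\ell_k)\,dx=\Delta_k/\e_k$. The product rule therefore gives
\[
\Pi_k=\frac{\e_{k-1}}{\e_k}\Delta_k+\frac{\e_k}{\e_{k-1}}\Delta_{k-1}+(-1)^k(A_k-A_{k+1}).
\]
This is exact for $k\ge1$. For $k=0$ it holds with an error $O(1)$ from the endpoints.

Let $q_K\le M<q_{K+1}$. Multiply by $(-1)^k$ and sum over $0\le k\le K$. Since $\Delta_{-1}=0$, $\e_{k+1}-\e_{k-1}=a_{k+1}\e_k$ and $|\e_{K+1}|<|\e_K|$, we get
\[
A_0-A_{K+1}=\sum_{k=0}^K(-1)^k(a_{k+1}\Delta_k+\Pi_k)+O(1).
\]
Finally, $A_{K+1}$ has at most one term, because $M|\e_K|<1$.
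\end{proof}

\subsection{Dependence on the shift}
\begin{lemma}\label{lem:shift}
For every irrational $\beta$, every $K\ge0$ and all $\xi,\xi'\in\R$,
\[
\sum_{k=0}^K\bigl(W_k(\beta,\xi')-W_k(\beta,\xi)\bigr)\ll1+q_{K+1}\|\xi'-\xi\| .
\]
\end{lemma}

\begin{proof}
The function $\xi\mapsto\sum_{k\le K}W_k(\beta,\xi)$ has period $1$ and is piecewise smooth. Its derivative telescopes:
\[
\sum_{k=0}^K(-1)^k\bigl(q_{k+1}\psi(q_k\xi)+q_k\psi(q_{k-1}\xi)\bigr)=(-1)^Kq_{K+1}\psi(q_K\xi)-\tfrac12 .
\]
At an integer only $W_0$ jumps. Suppose that $\xi\notin\Z$ and $q_k\xi\in\Z$ with $1\le k<K$. Then $q_{k-1}\xi\equiv q_{k+1}\xi\not\equiv0\pmod1$, so the jumps that $\psi(q_k\xi)$ causes in $W_k$ and $W_{k+1}$ cancel. The sum therefore jumps only on $q_K^{-1}\Z$, and each jump is $O(1)$.
\end{proof}

\section{Proof of Theorem~\ref{thm: kesten}}\label{sec:proof}
\makeatletter\def\@currentlabel{\ref{thm:kesten}}\makeatother\label{thm: kesten}

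\subsection{Reduction to resonances}
\begin{proposition}\label{prop:trunc}
Consider a block. Let $\chi$ be $\omega$ or $\omega+\xi$. If the block has type $\infty$, or if $\xi\equiv0$, then $\chi=\xi$ is also allowed. Then
\[
\lim_{\delta\to0}\ \limsup\ \frac1T\,\E\Bigl|\sum_{k\sim\cT}\Bigl(W_k(\beta,\chi)-\frac{B(q_k\chi)}{z_k}\mathbf 1_{|z_k|\le1/(\delta T)}\Bigr)\Bigr|=0 .
\]
\end{proposition}

\begin{proof}
Let $X_t$, $t\in\cT$, be functions of $\alpha$. Let $s_t=2t$ for all $t$, or $s_t=t+\tau$ for all $t$. Put
\[
\gamma:=\max_t\bigl(\E|X_t-\E_{s_t+2g}X_t|+\E|\E_{s_t-2g}X_t|\bigr).
\]
If $t'-t\ge4g$, conditioning gives $|\E X_t\overline{X_{t'}}|\le2\gamma\max_t\sup|X_t|$. We draw two conclusions.
\begin{enumerate}
\item[(A)] If $|X_t|\ll1$ and $\gamma\to0$, then $\E|\sum X_t|^2=o(T^2)$.
\item[(B)] If $|X_t|\ll\sum_{k\sim t}\min(a_{k+1},\delta T)$ and $\gamma$ is negligible, then $\E|\sum X_t|^2\ll\delta T^2+o(T^2)$.
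\end{enumerate}
In (B), the pairs with $|t-t'|<4g$ are bounded by Lemma~\ref{lem:metric}(iii). It remains to split our sum into pieces of these two kinds.

\emph{The case $\chi=\xi$.} Put $r_k:=(-1)^ka_{k+1}-z_k^{-1}\mathbf 1_{|z_k|\le1/4}$. The $k$-th summand is
\[
\frac{B(q_k\xi)}{z_k}\mathbf 1_{1/(\delta T)<|z_k|\le1/4}
+\Bigl(r_kB(q_k\xi)+(-1)^k\psi(q_k\xi)\psi(q_{k-1}\xi)\Bigr).
\]
By Legendre's theorem, the first terms with $k\sim t$ form a slow sum over all of $\cF_t$. Each weight is odd about its fraction, so it has integral zero. By Lemma~\ref{lem:scales} and \eqref{eq:cf}, statement (B) applies.

The second terms with $k\sim t$ add up to $F(y_t)$, where
\[
F(\Lambda+v):=\sum_{(w,w')}\Bigl(r(w,w')B(v\wedge w)+\sgn(w_1)\,\psi(v\wedge w)\psi(v\wedge w')\Bigr),
\]
\[
r(w,w'):=\sgn(w_1)\bigl\lfloor|w_1'/w_1|\bigr\rfloor-\frac{\mathbf 1_{|w_1w_2|\le1/4}}{w_1w_2},
\]
and $(w,w')$ runs over the bases of $\Lambda$ with
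\[
1<w_2\le2,\qquad0<w_2'<w_2,\qquad w_1w_1'<0,\qquad|w_1|<|w_1'| .
\]
Indeed, the last three conditions characterize consecutive convergents \cite[Thm.~172]{HW}. For such a basis $|w_1|w_2'+|w_1'|w_2=1$. Hence $|r|\le4$, and both vectors have norm at most $2$. So $F$ is bounded, and it is continuous $\mu_\infty$-almost everywhere. Given $\Lambda$, the phases of a basis are uniform on $\T^2$, whence $\mu_\infty(F)=0$. For a block of type $\infty$, statement (A) now applies by Proposition~\ref{prop:local}.

If $\xi\equiv0$, the block has type $1$, and we use instead the function $\Lambda+v\mapsto F(\Lambda+0)$. It is continuous $\mu_1$-almost everywhere. It has $\mu_1$-mean zero, since it is odd under the reflection $(x_1,x_2)\mapsto(-x_1,x_2)$.

\emph{The cases $\chi=\omega$ and $\chi=\omega+\xi$.} By \eqref{eq:cf}, the $k$-th summand is
\[
(-1)^ka_{k+1}B(q_k\chi)\mathbf 1_{|z_k|>1/(\delta T)}
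+(-1)^k\psi(q_k\chi)\psi(q_{k-1}\chi)
+O\bigl(\mathbf 1_{|z_k|\le1/(\delta T)}\bigr).
\]
The sum of the last terms has bounded expectation, by Lemma~\ref{lem:metric}(ii). The irrational $\beta$ having a given $p/q\in\cF_t$ as a convergent $p_k/q_k$ fill two intervals, one on each side of $p/q$. On each of them $k$ and $q_{k-1}$ are constant, and $a_{k+1}$ is monotone. Thus the first terms with $k\sim t$ form a fast sum, and (B) applies.

For the middle terms, treat even and odd $k$ separately. The function $\psi(x)\psi(y)$ lies between two trigonometric polynomials with arbitrarily small constant terms. So it suffices to apply (A) to
\[
X_t=\sum_{k\sim t,\ k\text{ of given parity}}e(n_k\chi),\qquad n_k=jq_k+j'q_{k-1},
\]
for each fixed $(j,j')\ne(0,0)$. The integer vector $(jp_k+j'p_{k-1},n_k)$ is nonzero, and
\[
|n_k\beta-(jp_k+j'p_{k-1})|\ll2^{-t}.
\]
Hence $n_k\ne0$, and by \eqref{eq:union} the probability that $|n_k|<2^{t-g}$ for some $k\sim t$ is $O(2^{-g})$. Without these terms $X_t$ is a fast sum. So (A) applies by Lemma~\ref{lem:scales}.
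\end{proof}

\subsection{The Cauchy law}
\begin{proposition}\label{prop:cauchy}
To each block of a compatible family attach a sum $\Sigma_i$ of one of the following forms:
\begin{align}
&\pm\sum_{k\sim\cT}\bigl(W_k(\beta,\omega)-W_k(\beta,\xi)\bigr),&&\text{for a block of type }\infty,\label{eq:I}\\
&\sum_{k\sim\cT}\bigl(W_k(\beta,\omega+\xi)-W_k(\beta,\omega)\bigr),&&\text{for a block of type }d,\ 2\le d\le\infty.\label{eq:II}
\end{align}
Then $4\pi T^{-1}\sum_i\Sigma_i\Rightarrow(\sum_i\lambda_i)\,\Cau$.
\end{proposition}

\begin{proof}
Let $Y_i(\theta,\theta')$ be $\pm(B(\theta')-B(\theta))$ in the first case and $B(\theta'+\theta)-B(\theta')$ in the second. By Proposition~\ref{prop:trunc}, it suffices to find the limit in law of
\[
\sum_{(i,z,\theta,\theta')\in\Xi,\ |z|\le1/\delta}\frac{Y_i(\theta,\theta')}z,
\]
and then to let $\delta\to0$. The limiting Poisson process almost surely has no point with $z\in\{0,\pm1/\delta\}$. By Proposition~\ref{prop:poisson} and the continuous mapping theorem, the characteristic function of this sum at $x$ converges to
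\[
\exp\Bigl(\sum_i\frac{6\lambda_i}{\pi^2}\iint\int_{|z|\le1/\delta}\bigl(\cos(xY_i/z)-1\bigr)\,dz\,d\nu_{d_i}\,d\theta'\Bigr).
\]
Since $\int_\R(1-\cos(c/z))\,dz=\pi|c|$, the limit as $\delta\to0$ is
\begin{equation}\label{eq:char}
\exp\Bigl(-\frac6\pi|x|\sum_i\lambda_i\iint|Y_i|\,d\nu_{d_i}\,d\theta'\Bigr).
\end{equation}

It remains to show that each double integral is $\frac1{24}$. A change of variables reduces the first case to the second with $d=\infty$. For $\theta\in[0,1)$, the function $\theta'\mapsto B(\theta'+\theta)-B(\theta')$ has mean zero and consists of two linear pieces. Its oscillation is $\theta(1-\theta)$. Therefore
\[
\int|B(\theta'+\theta)-B(\theta')|\,d\theta'=\frac{\theta(1-\theta)}4=\frac1{24}-\frac{B(\theta)}2 .
\]
Clearly $\int B\,d\nu_\infty=0$. For every $n\ge1$ we have $\sum_{a\bmod n}B(a/n)=B(0)/n$. So the sum of $B(b_1)$ over all $n$-torsion points $b\in\T^2$ equals $B(0)$. By M\"obius inversion, the sum over the points of exact order $d$ vanishes for $d\ge2$. Thus $\int B\,d\nu_d=0$ in all the cases considered.
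\end{proof}

\subsection{Choice of the blocks}\label{sec:end}
We expand $S_M$ by Lemma~\ref{lem:recip}. By Lemma~\ref{lem:metric}(i), any $O(g^2)$ consecutive levels contribute $O_\Pb(g^2\log g)=o_\Pb(T)$, and may be discarded.

From now on $\phi$ is irrational. In a bounded interval, the sets $\{\beta:\|n\beta+j\phi(\beta)\|\le\eta\}$ decrease to a null set as $\eta\to0$. Hence every block with $\xi=\phi(\beta)$ has type $\infty$.

\begin{proof}[Proof of Theorem~\ref{thm:kesten}(a)]
Take the single block with $\cT=[g^2,\tau-g^2]$, $\beta=\alpha$ and $\xi=\phi(\alpha)$. Then $\lambda=1$, and $S_M(\alpha)$ equals the sum \eqref{eq:I} up to $o_\Pb(T)$. Apply Proposition~\ref{prop:cauchy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kesten}(b)]
It suffices to show that every subsequence has a further subsequence along which the assertion holds. Put $\kappa:=Mh$ and $\sigma:=\lfloor\log_2h^{-1/2}\rfloor$. Let $\sigma_0$ be the largest integer with $\sigma_0\le\sigma$ and $2^{\sigma_0}\|\kappa\|\le1$. Then $4^{\tau-\sigma}\asymp M^2h$ and $2^{\sigma-\sigma_0}\asymp1+\|\kappa\|h^{-1/2}$, so
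\begin{equation}\label{eq:length}
\bigl(2(\tau-\sigma)+(\sigma-\sigma_0)\bigr)\log2=T+O(1).
\end{equation}
Since $\|\kappa\|\le Mh$, we also have $\tau-\sigma\asymp T$.

\emph{High levels.} Take the two blocks with $\cT=[\sigma+g^2,\tau-g^2]$, $\beta\in\{\alpha,\alpha+h\}$ and $\xi=\phi(\beta)$. Up to $o_\Pb(T)$, the levels $t\ge\sigma-g^2$ contribute to $S_M(\alpha+h)-S_M(\alpha)$ the two corresponding sums \eqref{eq:I}.

\emph{Low levels.} The remaining convergents are those with $q_k\le Q:=2^{\sigma-g^2}$. If $Q<1$ there are none. Otherwise let $K$ be the last index with $q_K(\alpha)\le Q$. By Lemma~\ref{lem:metric}(iv), $q_{K+1}=O_\Pb(Q)$. The probability that $[\alpha,\alpha+h]$ contains a fraction with denominator at most $2^gQ$ is $O(h4^gQ^2)=o(1)$. The numbers sharing $a_0,\dots,a_{K+1}$ with $\alpha$ form an interval whose endpoints have denominators at most $2q_{K+1}$. So, with probability $1-o(1)$, the numbers $\alpha$ and $\alpha+h$ have the same $K$ and the same functions $W_0,\dots,W_K$.

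Moreover $|\phi(\alpha+h)-\phi(\alpha)|\ll h^{1/2}\le1/Q$. By Lemma~\ref{lem:shift}, the low levels therefore contribute
\[
\sum_{k\le K}\bigl(W_k(\alpha,\omega+\kappa)-W_k(\alpha,\omega)\bigr)+O_\Pb(1),\qquad\omega=\phi(\alpha)+M\alpha .
\]
By Lemmas~\ref{lem:shift} and~\ref{lem:metric}(iv) again, the terms with $q_k\le\min(Q,2^{\sigma_0})$ add up to $O_\Pb(1)$. Up to $o_\Pb(T)$, we are left with the sum \eqref{eq:II} for
\[
\cT'=[\sigma_0+g^2,\sigma-g^2),\qquad\beta=\alpha,\qquad\xi\equiv\kappa .
\]
The set $\cT'$ may be empty. In all cases $|\cT'|=\sigma-\sigma_0+O(g^2)$.

\emph{The type of the low levels.} For $\xi\equiv\kappa$, condition \eqref{eq:type} is automatic when $n\ne0$. For $n=0$ it says that $\|j\kappa\|>2^{g-t}$ eventually. Pass to a subsequence along which $\kappa$ converges in $\T$. If the limit is irrational, the block has type $\infty$.

Suppose that the limit is a reduced fraction $a/d$, and put $\eta:=\|\kappa-a/d\|$. For each fixed $j\ge1$ we eventually have $\|j\kappa\|\ge\eta$. So the levels in $\cT'$ with $2^t\eta>2^g$ form a block of type $\infty$, and those with $2^t\eta\le2^{-g}$ form a block of type $d$. We discard the $O(g)$ levels in between. The second block is empty when $d=1$. Indeed, $\cT'\ne\emptyset$ forces $\sigma_0<\sigma$, and then $2^t\|\kappa\|>1$ on $\cT'$.

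\emph{Conclusion.} Along a further subsequence our blocks form a compatible family, and $\sum\lambda_i=1$ by \eqref{eq:length}. Proposition~\ref{prop:cauchy} completes the proof.
\end{proof}

\section{Proofs of Theorem~\ref{thm:sqrt} and Proposition~\ref{prop:sharp}}

\subsection{Proof of Theorem~\ref{thm:sqrt}}
Put
\[
M=\lfloor\sqrt N\rfloor,\qquad\alpha=2x,\qquad h=2L/N,\qquad\phi(\alpha)=\alpha^2/4 .
\]
The function $\phi$ is irrational, since $\phi(\alpha)\in\Q+\Q\alpha$ for only countably many $\alpha$. The set defining $V_{N,L}(x)$ consists of the intervals
\[
\bigl((m+x)^2,(m+x+L/N)^2\bigr],\qquad1\le m\le M-2,
\]
and at most four others. An interval $(A,A']$ contains $A'-A-\psi(A')+\psi(A)$ integers, and $\psi((m+x)^2)=\psi(m\alpha+\phi(\alpha))$. Hence
\[
\mathcal N_{N,L}(x)-V_{N,L}(x)=-\bigl(S_M(\alpha+h)-S_M(\alpha)\bigr)+O(1).
\]
We have $M^2h\asymp L$, $M^2\sqrt h\asymp\sqrt{LN}$ and $Mh=2L/\sqrt N+O(L/N)$. Since $\sqrt{LN}\cdot L/N\le L$, it follows that
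\[
M^2h+M^2\sqrt h\,\|Mh\|\asymp L+\sqrt{LN}\,\|2L/\sqrt N\| .
\]
The result follows from Theorem~\ref{thm:kesten}(b) and the symmetry of $\Cau$.\qed

\subsection{Proof of Proposition~\ref{prop:sharp}}
First take $\phi\equiv0$. The block used for Theorem~\ref{thm:kesten}(a) now has type $1$, and Propositions~\ref{prop:poisson} and~\ref{prop:trunc} still apply. In \eqref{eq:char} the double integral becomes $\int(B(0)-B(\theta'))\,d\theta'=\frac1{12}$. Hence
\begin{equation}\label{eq:zero}
\frac{4\pi}{\log M}\sum_{m\le M}\psi(m\alpha)\ \Rightarrow\ 2\Cau .
\end{equation}

Now put $Q_1=2$, $M_i=2^{Q_i^2}$, $Q_{i+1}=M_i^2$, and
\[
\phi(\alpha):=\sum_{i\ge1}\ \min_{1\le q\le Q_i}\|q\alpha\| .
\]
The $i$-th summand is $Q_i$-Lipschitz, and it is at most $1/Q_i$ by Dirichlet's theorem. As $\sum_i\min(Q_i\delta,1/Q_i)\ll\delta^{1/2}$, the function $\phi$ is $\frac12$-H\"older. For irrational $\alpha$ and every $i$,
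\[
\phi(\alpha)\equiv n_i\alpha+\eta_i\pmod1,\qquad|n_i|\le2Q_i,\qquad0<\eta_i\le2/M_i^2 .
\]
If $j\phi(\alpha)\equiv n\alpha\pmod1$ with $j\ge1$, then $0<\|(n-jn_i)\alpha\|\le2j/M_i^2$ for all large $i$. Such an $\alpha$ is a Liouville number. Thus $\phi$ is irrational.

Finally, shifting the index of summation gives
\[
S_{M_i}(\alpha)=\sum_{m\le M_i}\psi(m\alpha+\eta_i)+O(Q_i).
\]
Removing $\eta_i$ changes this by $O(1)$, unless $\|m\alpha\|\le2/M_i^2$ for some $m\le M_i$. That event has probability $o(1)$, by \eqref{eq:union}. Since $Q_i=o(\log M_i)$, the proposition follows from \eqref{eq:zero}.\qed

\appendix
\section{Auxiliary estimates}
We prove two elementary lemmas used above. The first collects standard facts from the metric theory of continued fractions.

\begin{lemma}\label{lem:metric}
Let $\cT$ be a set of $n\ll T$ consecutive levels, and fix $0<\delta\le1$.
\begin{enumerate}
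\item[(i)] $\sum_{k\sim\cT}a_{k+1}=O_\Pb(n\log(n+2))$.
\item[(ii)] The number of $k\sim\cT$ with $|z_k|\le1/(\delta T)$ has bounded exponential moments of every order.
\item[(iii)] With $\tilde a_k:=\min(a_k,\delta T)$, and an implied constant independent of $\delta$,
\[
\E\sum_{k,k'\sim\cT,\ |k-k'|\le8g}\tilde a_{k+1}\tilde a_{k'+1}\ll\delta T^2+gT\log^2T .
\]
\item[(iv)] If $Q\ge1$ and $K$ is the last index with $q_K\le Q$, then $q_{K+1}=O_\Pb(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The law of $\beta\bmod1$ has bounded density, so we may assume that it is uniform. Then
\[
\Pb(a_{k+1}\ge A\mid a_1,\dots,a_k)\le2/A .
\]
The first index $k_0$ whose level is at least $\min\cT$ is a stopping time, and every $k\sim\cT$ lies in $[k_0,k_0+2n)$. So $a_{k_0+1},\dots,a_{k_0+2n}$ are stochastically dominated by independent variables $U_1,\dots,U_{2n}$ with $\Pb(U_l\ge A)=\min(1,2/A)$.

Part (i) follows by truncating the $U_l$ at a large multiple of $n$. By \eqref{eq:cf}, the number in (ii) is dominated by a binomial variable with bounded mean. Part (iii) follows from $\E\min(U_l,\delta T)\ll\log T$ and $\E\min(U_l,\delta T)^2\le4\delta T$. Finally, $q_{K+1}>RQ$ implies $\|q_K\beta\|<1/(RQ)$, and this has probability $O(1/R)$ by \eqref{eq:union}.
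\end{proof}

The second lemma says that a small translate of the Farey sequence rarely comes close to the Farey sequence.

\begin{lemma}\label{lem:pairs}
Fix $R\ge1$. Suppose that $h\to0^+$, $Q^2h\to\infty$ and $\delta\to0$. Then there are $o(Q^2)$ pairs of reduced fractions with
\[
0\le\frac pq<1,\qquad\frac QR\le q,q'\le Q,\qquad\Bigl|\frac{p'}{q'}-\frac pq-h\Bigr|\le\frac\delta{Q^2}.
\]
\end{lemma}

\begin{proof}
Write $q'/q=r'/r$ in lowest terms, so that $r\mid q$, $r'\mid q'$ and $r'\le Rr$. Put $k=rp'-r'p$. The fraction $k/r'=qp'/q'-p$ is reduced, and
\begin{equation}\label{eq:kr}
|k/r'-hq|\le\delta/Q .
\end{equation}
The triple $(q,r,k/r')$ determines $q'$ and the class of $p$ modulo $r$. It therefore comes from at most $q/r$ pairs. Fractions with denominator at most $Rr$ are $(Rr)^{-2}$-separated. So for given $q$ and $r$, at most $1+2\delta R^2r^2/Q$ of them satisfy \eqref{eq:kr}.

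Fix $G\ge1$. The number of pairs with $r>G$ is at most
\[
\sum_{G<r\le Q}\ \sum_{q\le Q,\ r\mid q}\frac qr\Bigl(1+\frac{2\delta R^2r^2}Q\Bigr)\ll_R\frac{Q^2}G+\delta Q^2 .
\]
For $r\le G$, each $q$ accounts for $O_{G,R}(Q)$ pairs. By \eqref{eq:kr}, such a $q$ eventually satisfies $\|\eta q\|\le1/Q$ for one of the numbers $\eta=r'h$, $r'\le RG$. Sorting the $q\le Q$ by the integer nearest to $\eta q$, we find at most
\[
(Q\eta+2)\Bigl(1+\frac2{Q\eta}\Bigr)=Q\eta+4+\frac4{Q\eta}=o(Q)
\]
solutions. So the pairs with $r\le G$ number $o(Q^2)$. Now let $G\to\infty$.
\end{proof}

\begin{thebibliography}{EMV15}

\bibitem[ADG26]{ADG} G.~Aggarwal, S.~Das and A.~Ghosh, \emph{Effective multi-equidistribution for translates of unipotent flows and central limit theorems in inhomogeneous Diophantine approximation}, arXiv:2605.00507.

\bibitem[BeV10]{BeV} V.~Beresnevich and S.~Velani, \emph{An inhomogeneous transference principle and Diophantine approximation}, Proc. Lond. Math. Soc. 101 (2010).

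\bibitem[Bo23a]{Bo1} B.~Borda, \emph{Limit laws of maximal Birkhoff sums for circle rotations via quantum modular forms}, arXiv:2303.07796.

\bibitem[Bo23b]{Bo2} B.~Borda, \emph{Equidistribution of continued fraction convergents in $\SL(2,\Z_m)$ with an application to local discrepancy}, arXiv:2303.08504.

\bibitem[BV16]{BV} T.~Browning and I.~Vinogradov, \emph{Effective Ratner theorem for $\SL(2,\R)\ltimes\R^2$ and gaps in $\sqrt n$ modulo $1$}, J. Lond. Math. Soc. 94 (2016).

\bibitem[DF15]{DFs} D.~Dolgopyat and B.~Fayad, \emph{Limit theorems for toral translations}, Proc. Sympos. Pure Math. 89 (2015); arXiv:2006.11748.

\bibitem[DF20]{DF} D.~Dolgopyat and B.~Fayad, \emph{Deviations of ergodic sums for toral translations II. Boxes}, Publ. Math. IH\'ES 132 (2020).

\bibitem[DS20]{DS} D.~Dolgopyat and O.~Sarig, \emph{Quenched and annealed temporal limit theorems for circle rotations}, Ast\'erisque 415 (2020).

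\bibitem[EMV15]{EMV} D.~El-Baz, J.~Marklof and I.~Vinogradov, \emph{The two-point correlation function of the fractional parts of $\sqrt n$ is Poisson}, Proc. Amer. Math. Soc. 143 (2015), 2815--2828.

\bibitem[EM04]{EM} N.~Elkies and C.~McMullen, \emph{Gaps in $\sqrt n$ mod $1$ and ergodic theory}, Duke Math. J. 123 (2004), 95--139.

\bibitem[HL22]{HL} G.~H.~Hardy and J.~E.~Littlewood, \emph{Some problems of Diophantine approximation: the lattice-points of a right-angled triangle}, Proc. London Math. Soc. (2) 20 (1922).

\bibitem[HW]{HW} G.~H.~Hardy and E.~M.~Wright, \emph{An Introduction to the Theory of Numbers}, Oxford University Press.

\bibitem[Ke60]{K} H.~Kesten, \emph{Uniform distribution mod $1$}, Ann. of Math. 71 (1960), 445--471.

\bibitem[Kim24]{Kim} W.~Kim, \emph{Effective equidistribution of expanding translates in the space of affine lattices}, Duke Math. J. 173 (2024); numbering as in arXiv:2110.00706.

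\bibitem[KM96]{KM} D.~Kleinbock and G.~Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. Ser. 2, 171 (1996), 141--172.

\bibitem[Kn77]{Knuth} D.~E.~Knuth, \emph{Notes on generalized Dedekind sums}, Acta Arith. 33 (1977), 297--325.

\bibitem[Lu20]{Lutsko} C.~Lutsko, \emph{Long-range correlations of sequences modulo $1$}, arXiv:2007.09292.

\bibitem[RT24]{RT} M.~Radziwi{\l}{\l} and N.~Technau, \emph{Gap distribution of $\sqrt n$ mod $1$ and the circle method}, arXiv:2403.16493.

\bibitem[St15]{Str} A.~Str\"ombergsson, \emph{An effective Ratner equidistribution result for $\SL(2,\R)\ltimes\R^2$}, Duke Math. J. 164 (2015).

\bibitem[Ye22]{Yesha} N.~Yesha, \emph{Intermediate-scale statistics for real-valued lacunary sequences}, arXiv:2208.04702.

\end{thebibliography}
\end{document}
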